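\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\bepr}{\noindent{\em Proof.} }
\newcommand{\enpr}{\hfill \rule{.5em}{.5em}\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\sgn}{{\rm sgn}}

\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\title{Global regularity for planar flows\\ of the hard-sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Boltzmann equation for hard spheres, with three velocity variables and one space variable, is globally well-posed for bounded data of arbitrary size that decay polynomially in the velocity. The collision kernel is not truncated. The result covers periodic flows, flows on the line between two arbitrary Maxwellian states, and flows between two diffusive walls. Periodic solutions stay bounded uniformly in time, converge exponentially to equilibrium, and coincide with every DiPerna--Lions solution having the same datum. The proof combines a determinantal upper bound for the gain term, an interaction functional of Bony--Glimm type, and the $H$-theorem.
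\end{abstract}

\paragraph{Notations.}
The velocity is $v=(v_1,v_2,v_3)\in\R^3$, and $\jv=(1+|v|^2)^{1/2}$. Notice that $|u-v|\le\ju\jv$. The position $x$ runs over $X$, which is the circle $\T=\R/\Z$, the line $\R$, or the interval $(0,1)$. The transport operator is $\cT=\partial_t+v_1\partial_x$. We fix once and for all an exponent $k>7$, and we put
$$w(v)=\jv^{-k},\qquad\|F\|_j=\mathop{\rm ess\,sup}\,\jv^j|F|.$$
The supremum is taken over $v$, or over $(x,v)$ if $F$ depends on $x$. For a function $F$ of the velocity, we set
$$\nu_F(v)=\int_{\R^3}|u-v|\,F(u)\,du,\qquad\nu^i_F(v)=\int_{\R^3}|u_i-v_i|\,F(u)\,du.$$
A {\em Maxwellian} is a function $\alpha\exp(-\beta|v-\bar u|^2)$ with constants $\alpha,\beta>0$ and $\bar u\in\R^3$. The cone of positive definite symmetric matrices is ${\bf SPD}_3$. The constants $C$ may change from line to line, and may always depend on $k$.

\section{Motivations}

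A planar flow of a gas of hard spheres is described by a density $f(t,x,v)\ge0$ that solves
\begin{equation}\label{B}
\partial_tf+v_1\partial_xf=Q(f):=Q^+(f,f)-f\nu_f.
\end{equation}
We write the gain term in Carleman's form, which is symmetric in $(F,G)$:
\begin{equation}\label{Carl}
\begin{split}
Q^+(F,G)(v)&=\frac1\pi\iint F(v+a)\,G(v+b)\,\delta_0(a\cdot b)\,da\,db\\
&=\frac1\pi\int_{\R^3}\frac{F(v+a)}{|a|}\left(\int_{a^\perp}G(v+b)\,db\right)da.
\end{split}
\end{equation}
The four velocities of a collision are the vertices $v$, $v'=v+a$, $v_*=v+a+b$, $v'_*=v+b$ of a rectangle. The measure $d\Omega=\frac1\pi\delta_0(a\cdot b)\,da\,db\,dv$ is invariant under the relabellings of this rectangle. For fixed $(v,v_*)$, it has mass $|v-v_*|$ and it distributes the direction of $v'-v'_*$ uniformly over the sphere. Thus $Q$ is the usual hard-sphere operator. Its normalization is irrelevant, since our data have arbitrary size. With the customary abbreviations $F_*=F(v_*)$, etc., the entropy production is
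$$\sigma[F]=\frac14\int(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\Omega\in[0,+\infty].$$

\subsection{What is known for large data?}

Global bounded solutions are known when the gas is spatially homogeneous (Carleman \cite{Car}), and in perturbative regimes: near an equilibrium \cite{Uk,GMM}, near vacuum \cite{IS}, near a homogeneous solution \cite{AEP}, or at large amplitude under integral smallness conditions \cite{DHWY}. See \cite{HJKLP} for a recent conditional approach. For general data one has the renormalized solutions of DiPerna and Lions \cite{DPL}. These are not known to be distributional solutions, nor to conserve energy. In three space dimensions, their uniqueness fails for some data of finite mass, energy and entropy, according to the recent preprint \cite{OAI}. Far from equilibrium, the decay rates of Desvillettes and Villani \cite{DV} and of Gualdani, Mischler and Mouhot \cite{GMM} are conditional upon uniform bounds for the solution.

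Serre \cite{Ser} applied his inequality for divergence-free positive tensors to the moments of $f$. He obtained a space-time estimate for a determinant, which measures how far $f(t,x,\cdot)$ is from being carried by a hyperplane. He observed that the $H$-theorem penalizes precisely such flat distributions, and he anticipated that both facts together would control $f$. He also asked whether large data give rise to distributional solutions. We carry out this programme for planar flows, where the control turns out to be pointwise.

In one space dimension, Serre's determinant is, up to a factor, the integrand
\begin{equation}\label{bony}
\iint(v_1-v_{*1})^2ff_*\,dv\,dv_*
\end{equation}
of Bony's functional. For discrete velocity models, global bounded solutions in one space dimension go back to Tartar \cite{Tar}, Beale \cite{Bea} and Bony \cite{Bony}. The extension to (\ref{B}) meets three obstacles. Collisions occur at the rate $|v-v_*|$, which (\ref{bony}) does not control when $v-v_*$ is small. Neither does it when $v-v_*$ is nearly orthogonal to the $x$-axis. Finally, the rate is unbounded for large velocities.

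The planar problem has been studied by Arkeryd \cite{Ark}, Cercignani \cite{Cer95}, Cercignani and Illner \cite{CI}, Biryuk, Craig and Panferov \cite{BCP}, and Wynter \cite{Wyn}, under assumptions on the kernel that exclude hard spheres. Cercignani \cite{Cer05} avoided truncations by weakening the notion of solution. To our knowledge, neither boundedness nor uniqueness was known for large planar flows of hard spheres.

\subsection{A determinantal bound for the gain term}

The following inequality says that a flat distribution produces little gain on its own plane.

\begin{prop}\label{p:det}
Let $F,G\ge0$ be bounded, let $\lambda>0$, and let $P\in{\bf SPD}_3$ satisfy $\det P=1$. Then, for every $v$,
\begin{equation}\label{det}
Q^+(F,G)(v)\le\lambda\|G\|_\infty\int|Pa|\,F(v+a)\,da+\frac1\lambda\|F\|_\infty\int|Pa|\,G(v+a)\,da.
\end{equation}
\end{prop}

\bepr
Let $S=P^{1/3}$ and $a\ne0$. The section of the ellipsoid $\{|Sb|\le r\}$ by the plane $a^\perp$ has area $\pi r^2|a|/|S^{-1}a|$. We take $r^2=\lambda|Sa|^2$. Because
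$$|Sa|^2=Pa\cdot S^{-1}a\le|Pa|\,|S^{-1}a|,$$
this area is at most $\pi\lambda|a|\,|Pa|$. The part of (\ref{Carl}) where $|Sb|^2\le\lambda|Sa|^2$ is therefore bounded by the first term on the right of (\ref{det}). For the other part, exchange $a$ and $b$.
\enpr

Optimizing over diagonal matrices yields
$$Q^+(F,F)\le6\,\|F\|_\infty\left(\nu_F^1\,\nu_F^2\,\nu_F^3\right)^{1/3}.$$
We shall use the choice $P={\rm diag}(\epsilon^{-2},\epsilon,\epsilon)$, which gives
\begin{equation}\label{aniso}
Q^+(F,F)\le2\,\|F\|_\infty\left(\epsilon\,\nu_F+\epsilon^{-2}\nu^1_F\right),\qquad\forall\,\epsilon>0.
\end{equation}
In a maximum principle, the first term of (\ref{aniso}) is absorbed by the loss term. The integral of $\nu^1$ along a characteristic is the mass that {\em crosses} this line in the $(t,x)$-plane. We shall bound it in terms of the mass and of the $L^1$-norm of the net collision term $Q(f)$. The latter is controlled by the entropy production, together with a variant of (\ref{bony}) in which the square is replaced by an absolute value.

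The results are stated in the next two sections. Section \ref{s:loc} treats the weights and the local theory. The main estimate is proved in Section \ref{s:main}. Sections \ref{s:exist} and \ref{s:appl} complete the proofs.

\section{General statements}

\begin{defin}
A {\em bounded solution} on $[0,T)$ is a function $f\ge0$ such that $\|f(t)\|_k$ is bounded on compact subsets of $[0,T)$, and which is absolutely continuous and satisfies (\ref{B}) along almost every characteristic.
\end{defin}

A bounded solution satisfies (\ref{B}), the local conservation laws of mass, momentum and energy, and the local entropy inequality, all in the sense of distributions. See Section \ref{ss:bal}.

\subsection{Periodic case}

\begin{thm}\label{th:per}
Let $X=\T$, and let $f_0\ge0$ satisfy $0<\|f_0\|_k<\infty$. Then (\ref{B}) has a unique bounded solution on $[0,+\infty)$ with datum $f_0$, and
\begin{equation}\label{unif}
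\sup_{t\ge0}\|f(t)\|_k\le C\,(1+\|f_0\|_k).
\end{equation}
The constant depends only on $k$, on a positive lower bound for the mass $\iint f_0$, and on an upper bound for $\iint f_0(\jv^2+\log^+f_0)$.

If $f_0$ is smooth and all its derivatives have finite norms $\|\cdot\|_j$ for every $j$, then $f$ is smooth and has the same property, locally uniformly in time.
\end{thm}

The scaling $f\mapsto\lambda f(\lambda t,\lambda x,v)$ allows any period. Flows between two specularly reflecting walls are covered as well, by extending $f$ evenly in $(x,v_1)$.

\subsection{The whole line}

\begin{thm}\label{th:line}
Let $X=\R$, and let $M_-,M_+$ be two Maxwellians. Let $f_0\ge0$ satisfy $\|f_0\|_k<\infty$ and
$$\int_{\pm x>0}\int_{\R^3}\jv^2|f_0-M_\pm|\,dv\,dx<\infty.$$
Then (\ref{B}) has a unique bounded solution on $[0,+\infty)$ with datum $f_0$. Smoothness propagates as in Theorem \ref{th:per}. The same holds with $M_-=M_+=0$, provided that $\iint|x|f_0<\infty$.
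\end{thm}

In particular, every Riemann problem for the hard-sphere Boltzmann equation has a unique global solution, whatever the strength of the jump.

\subsection{Bounded domain}

Let $X=(0,1)$. Let $M_0,M_1$ be two Maxwellians, even in $v_1$, normalized by $\int_{v_1>0}v_1M_i\,dv=1$. Their temperatures and tangential velocities are arbitrary. The diffuse reflection conditions are
\begin{equation}\label{wall}
\begin{aligned}
f(t,0,v)&=j_0(t)M_0(v)\quad(v_1>0),&\qquad j_0(t)&=\int_{v_1<0}|v_1|f(t,0,v)\,dv,\\
f(t,1,v)&=j_1(t)M_1(v)\quad(v_1<0),& j_1(t)&=\int_{v_1>0}|v_1|f(t,1,v)\,dv,
\end{aligned}
\end{equation}
where the traces are taken along characteristics. This is the setting of the plane Couette flow and of heat transfer between plates.

\begin{thm}\label{th:wall}
For every $f_0\ge0$ with $\|f_0\|_k<\infty$, the problem (\ref{B}), (\ref{wall}) has a unique bounded solution on $[0,+\infty)$ with datum $f_0$.
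\end{thm}

\subsection{The {\em a priori} estimate}

Behind these statements lies the fact that the physical estimates control the weighted sup-norm.

\begin{thm}\label{th:apriori}
Let $X=\T$ or $\R$, and let $f$ be a bounded solution on $[0,T)$, with $T<\infty$. Assume that, for some constants $L_0\ge0$ and $H\ge1$,
\begin{equation}\label{H}
\sup_{t<T}\iint_{\{f>L_0w\}}f\,(\jv^2+\log^+f)\,dv\,dx\le H,\qquad\int_0^T\!\!\int_X\sigma[f]\,dx\,dt\le H.
\end{equation}
Then $\sup_{t<T}\|f(t)\|_k\le C(1+\|f_0\|_k)$, where $C=C(k,L_0,H,T)$.

If $X=\T$ and $L_0=0$, then $C$ can be chosen to depend only on $k$, $H$ and a positive lower bound for the mass.
\end{thm}

\paragraph{Remark.} The proof uses the planar symmetry, through the fact that a characteristic separates the $(t,x)$-plane. It also uses that, for hard spheres, the collision rate $|v-v_*|$ and the crossing rate $|v_1-v_{*1}|$ have the same homogeneity. We do not treat softer kernels, nor general data in two or three space variables.

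\section{Applications}

\subsection{Trend to equilibrium}

For planar periodic flows, the exponential $H$-theorem becomes unconditional.

\begin{thm}\label{th:eq}
Let $f$ be as in Theorem \ref{th:per}, and let $M$ be the Maxwellian with the same mass, momentum and energy as $f_0$. For every $0\le j<k$, there exist $C,\lambda>0$, depending on $f_0$ and $j$, such that
$$\|f(t)-M\|_j\le Ce^{-\lambda t},\qquad\forall\,t\ge0.$$
\end{thm}

\subsection{Renormalized solutions}

We may view $f$ as a solution of the full Boltzmann equation on $\T^3$, where $\cT=\partial_t+v\cdot\nabla_x$. A DiPerna--Lions solution $F\ge0$ on $\T^3$ has the following properties \cite{DPL}, which are the only ones that we use. It belongs to $C([0,\infty);L^1)$. It satisfies $\iint\jv^2F(t)\le\iint\jv^2F(0)<\infty$. Along almost every characteristic, the gain and loss terms are locally integrable and the equation holds.

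\begin{cor}\label{c:ws}
Let $f$ be as in Theorem \ref{th:per}. There is a constant $C$ such that every DiPerna--Lions solution $F$ on $\T^3$, planar or not, satisfies
$$\iint\jv^2|F-f|(t)\,dv\,dx\le e^{Ct}\iint\jv^2|F-f|(0)\,dv\,dx.$$
In particular, $F(0)=f_0$ implies $F=f$.
\end{cor}

For rough planar data, we obtain a positive answer to Serre's question, with gain and loss terms that are separately integrable.

\begin{cor}\label{c:weak}
Let $f_0\ge0$ on $\T\times\R^3$ satisfy $\iint f_0(\jv^2+\log^+f_0)<\infty$. Then (\ref{B}) has a global distributional solution with datum $f_0$, such that
$$\int_0^T\!\!\iint Q^+(f,f)=\int_0^T\!\!\iint f\nu_f\le C(1+T),\qquad\forall\,T>0.$$
\end{cor}

\subsection{Three-dimensional flows}

\begin{cor}\label{c:3d}
Let $f_0$ be as in Theorem \ref{th:per}. There exists $\epsilon>0$ with the following property. Let $F_0\ge0$ on $\T^3\times\R^3$ have the same mass, momentum and energy as $f_0$, with $\|F_0\|_k<\infty$ and $\|F_0-f_0\|_{k-1}\le\epsilon$. Then the three-dimensional equation has a unique global bounded solution with datum $F_0$.
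\end{cor}

\section{Weights and local theory}\label{s:loc}

\subsection{Slow and fast partners}

Since $k>7$, we may fix a number $\theta$ with $\frac4{k-3}<\theta<1$. Let $\delta\in(0,1)$. Given $v$, we split a function $F(u)$ into its slow and fast parts,
$$F^<=F\,{\bf1}_{\ju\le\delta|v|},\qquad F^>=F\,{\bf1}_{\ju>\delta|v|}.$$
The slow part vanishes unless $|v|\ge1/\delta$. We denote by $\chi(v)$ the indicator function of the latter set. The next lemma is a version of Carleman's estimate for large velocities \cite{Car}.

\begin{lemma}\label{l:slow}
If $\delta$ is small enough, then for $F,G\ge0$ and $j\in\{k-1,k\}$,
\begin{equation}\label{slow}
2\,Q^+(F^<,G)(v)\le\theta\,\chi(v)\,\jv^{-j}\,\|G\|_j\,\nu_F(v).
\end{equation}
\end{lemma}

\bepr
Let $u=v+a$ satisfy $\ju\le\delta|v|$. Then $(1-\delta)|v|\le|a|\le(1+\delta)|v|$ and $\jv\le(1+\delta)|v|$. The distance from the origin to the plane $v+a^\perp$ is $\ell=|v\cdot a|/|a|\ge\frac{1-\delta}{1+\delta}|v|$. Hence
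$$\frac2{\pi|a|}\int_{a^\perp}\langle v+b\rangle^{-j}db\le\frac4{j-2}\,\frac{\ell^{2-j}}{|a|}\le\frac4{k-3}\,(1+O(\delta))\,\jv^{-j}|a|.$$
It remains to integrate against $F^<(v+a)\,da$.
\enpr

We fix such a $\delta$. For a fast partner, $\ju>\delta|v|$, both $\jv$ and $|u-v|$ are at most $\frac2\delta\ju$. Therefore
\begin{equation}\label{fast}
\|F^>\|_\infty\le C\jv^{-j}\|F\|_j,\qquad\nu_{F^>}(v)\le\frac2\delta\int\ju F\,du.
\end{equation}
We also have
\begin{equation}\label{split}
Q^+(F,G)\le Q^+(F^<,G)+Q^+(G^<,F)+Q^+(F^>,G^>).
\end{equation}
Together with (\ref{det}) for $P=I_3$, these inequalities show that $Q^+(F,G)$ and $F\nu_G$ are bounded in the norm $\|\cdot\|_{k-1}$ by $C\|F\|_k\|G\|_k$. We need three finer estimates.

\begin{lemma}\label{l:gain}
Let $f,\tilde f\ge0$ be functions of $v$ with finite norms $\|\cdot\|_k$. Then
\begin{gather}
Q^+(f,f)\le w\,\|f\|_k\left(\theta\chi\nu_f+C\int\ju f\,du\right),\label{A}\\
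|Q^+(f,f)-Q^+(\tilde f,\tilde f)|\le\jv^{1-k}\|f-\tilde f\|_{k-1}\left(\theta\chi\nu_f+C\|f\|_{k-1}+C\|\tilde f\|_k\right).\label{diff}
\end{gather}
Moreover, for every $\alpha>0$ there is a constant $C_\alpha$ with the following property. If $K\ge\|f\|_k$, $L\ge0$ and $g=(f-Lw)_+$, then
\begin{equation}\label{key}
Q^+(f,f)\le w\left[(\theta\chi K+\alpha K+C_\alpha L)\,\nu_f+C_\alpha K\,\phi\right],
\end{equation}
where
\begin{equation}\label{phi}
\phi(v)=\int_{\ju>\delta|v|}|u_1-v_1|\,g(u)\,du.
\end{equation}
\end{lemma}

\bepr
Estimate (\ref{A}) follows from (\ref{split}), (\ref{slow}), (\ref{fast}), and (\ref{det}) with $P=I_3$, $\lambda=1$.

Let $z=|f-\tilde f|$. In (\ref{Carl}) we use $|f'f'_*-\tilde f'\tilde f'_*|\le f'z'_*+z'\tilde f'_*$, exchanging the roles of $v'$ and $v'_*$ when $v'_*$ is slow. The left-hand side of (\ref{diff}) is thus at most
$$2\,Q^+(f^<,z)+2\,Q^+(z^<,\tilde f)+Q^+(f^>+\tilde f^>,z^>).$$
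We apply (\ref{slow}) with $j=k-1$ to the first term. We apply it with $j=k$ to the second one, and use $\nu_z\le C\jv\|z\|_{k-1}$. The third term is bounded by (\ref{det}) and (\ref{fast}).

To prove (\ref{key}), write $f=g+f_\flat$ with $f_\flat=\min(f,Lw)$. Then
$$Q^+(f,f)\le2\,Q^+(f^<,f)+2\,Q^+(f_\flat^>,f^>)+Q^+(g^>,g^>).$$
The first term is at most $\theta\chi Kw\nu_f$. By (\ref{fast}) and (\ref{det}) with $P=I_3$, $\lambda=\epsilon$, the second one is at most $Cw(\epsilon K+L/\epsilon)\nu_f$. By (\ref{fast}) and (\ref{aniso}), the third one is at most $CKw(\epsilon\nu_f+\epsilon^{-2}\phi)$. We choose $\epsilon$ so that $2C\epsilon\le\alpha$.
\enpr

\subsection{Local existence and smoothness}\label{ss:loc}

Here $X$ is $\T$, $\R$ or $\T^3$. We shall use repeatedly the following fact. If $h,\nu,\varphi\ge0$ are functions of time and $A\ge0$ is a constant, then $h'+\nu h\le A\nu+\varphi$ implies
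\begin{equation}\label{ode}
h(t)\le h(s)+A+\int_s^t\exp\left(-\int_\tau^t\nu\right)\varphi(\tau)\,d\tau,\qquad s\le t.
\end{equation}

\begin{prop}\label{p:loc}
Every datum $f_0\ge0$ with $\|f_0\|_k<\infty$ generates a unique maximal bounded solution, on an interval $[0,T^*)$. If $T^*<\infty$, then $\|f(t)\|_k$ is unbounded as $t\to T^*$.
\end{prop}

\bepr
Let $K=1+\frac2{1-\theta}\|f_0\|_k$. Consider the functions $f\ge0$ on $[0,T]$ such that $\|f(t)\|_k\le K$. They form a complete space for the distance induced by $\sup_t\|\cdot\|_{k-1}$. Define $\Phi f\ge0$ by
$$(\cT+\nu_f)\Phi f=Q^+(f,f),\qquad\Phi f(0)=f_0.$$
By (\ref{A}) and (\ref{ode}), we have $\|\Phi f(t)\|_k\le\|f_0\|_k+\theta K+CK^2T$. Furthermore,
$$(\cT+\nu_f)(\Phi f-\Phi\tilde f)=Q^+(f,f)-Q^+(\tilde f,\tilde f)-(\Phi\tilde f)\,\nu_{f-\tilde f}.$$
By (\ref{diff}) and (\ref{ode}), $\Phi$ is Lipschitz with constant $\theta+CKT$. If $KT$ is less than a constant depending only on $k$, then $\Phi$ is a contraction of our space. This gives existence on a time interval that depends only on $\|f_0\|_k$. The same Lipschitz estimate gives uniqueness.
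\enpr

\paragraph{Smoothness.} Assume that $X=\T$ or $\R$, that $f_0$ is as in the last part of Theorem \ref{th:per}, and that $\|f(t)\|_k$ is bounded on $[0,T]$ for every $k$. The vector fields
$$Z\in\{\partial_x,\ t\partial_x+\partial_{v_1},\ \partial_{v_2},\ \partial_{v_3}\}$$
generate translations and Galilean transformations, which map solutions to solutions. Applying (\ref{diff}) and (\ref{ode}) to $f$ and its transforms, on successive short intervals, we bound $Zf$ in all the weighted norms.

Suppose that the $Z$-derivatives of order at most $N$ are so bounded, with $N\ge1$. A difference quotient $z$ of a derivative of order $N$, along the flow of some $Z$, solves
$$(\cT+\nu_f)z=2\,Q^+(f,z)-f\nu_z+R.$$
Here $R$ is a sum of gain and loss terms whose arguments are already controlled. By (\ref{split}), as in the proof of (\ref{diff}), the first two terms on the right are bounded by $\jv^{1-k}\|z\|_{k-1}(\theta\nu_f+C\|f\|_k)$. Hence (\ref{ode}) bounds $\|z\|_{k-1}$ on $[0,T]$, for every $k$. By induction, all the derivatives in $(x,v)$ are bounded in all the weighted norms. The equation gives the time derivatives.

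\subsection{Balance laws}\label{ss:bal}

For a bounded solution, the gain and loss terms are $O(\jv^{1-k})$. We may therefore integrate (\ref{B}) against $1$, $v$ and $|v|^2$, which yields the local conservation laws.

For the entropy, let $f_\epsilon=f+\epsilon e^{-|v|^2}$. We have $\|Q(f_\epsilon)-Q(f)\|_{k-1}=O(\epsilon)$ and $|\log f_\epsilon|\le C(|\log\epsilon|+|v|^2)$ for small $\epsilon$. Thus
$$\int\cT(f_\epsilon\log f_\epsilon)\,dv=\int(1+\log f_\epsilon)\,Q(f)\,dv=-\sigma[f_\epsilon]+O(\epsilon|\log\epsilon|).$$
Fatou's Lemma gives
\begin{equation}\label{ent}
\partial_t\int f\log f\,dv+\partial_x\int v_1f\log f\,dv+\sigma[f]\le0.
\end{equation}
When $X=(0,1)$, the same calculation gives the integrated balance laws, with their boundary terms.

\section{Proof of Theorem \protect\ref{th:apriori}}\label{s:main}

\subsection{Collisions versus crossings}

We denote the rates of collisions and of crossings by
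$$q[F]=\int F\nu_F\,dv,\qquad q_1[F]=\int F\nu^1_F\,dv.$$
The isotropy of the scattering allows us to compare them. Cercignani \cite{Cer95} used this isotropy for a similar purpose, in connection with (\ref{bony}).

\begin{lemma}\label{l:ent}
Let $F\ge0$ with $\|F\|_k<\infty$, and let $E\subset\R^3$ be measurable. Then
\begin{gather}
q[F]\le4\,q_1[F]+16\,\sigma[F],\label{iso}\\
\int_E|Q(F)|\,dv\le\sigma[F]+2\left(\sigma[F]\int_EF\nu_F\,dv\right)^{1/2}.\label{net}
\end{gather}
\end{lemma}

\bepr
Put $y=\sqrt{FF_*}$ and $y'=\sqrt{F'F'_*}$. We have $\int y^2d\Omega=\int y'^2d\Omega=q$. The inequality $(s-t)\log\frac st\ge4(\sqrt s-\sqrt t)^2$ gives $\int(y'-y)^2d\Omega\le\sigma$.

Let $\omega=(v-v_*)/|v-v_*|$, so that $q_1=\int|\omega_1|\,y^2d\Omega$. The mean value of $|\omega_1|$ over the sphere is $\frac12$. Exchanging the pairs $(v,v_*)$ and $(v',v'_*)$, we therefore find $\int|\omega_1|\,y'^2d\Omega=\frac12q$. Hence
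$$\frac q2-q_1\le\int|y'-y|\,(y'+y)\,d\Omega\le2\sqrt{q\sigma}\le\frac q4+4\sigma,$$
which is (\ref{iso}). For (\ref{net}), integrate $|y'^2-y^2|\le(y'-y)^2+2y|y'-y|$ over $\{v\in E\}$ and use the Cauchy--Schwarz inequality.
\enpr

\subsection{Counting the crossings}

The next lemma uses an interaction potential in the manner of Glimm \cite{Gli} and Bony \cite{Bony}. We set $\kappa=1$ if $X=\T$, and $\kappa=0$ if $X=\R$.

\begin{lemma}\label{l:cross}
Let $I$ be a compact time interval. Let $g\ge0$, with $\|g(t)\|_k$ bounded, solve $\cT g=S$ in $I\times X\times\R^3$. Assume that
$$\sup_{t\in I}\iint\jv g\,dv\,dx\le m,\qquad\int_I\!\iint|S|\,dv\,dx\,dt\le\Sigma.$$
Given $c\in\R$ and a measurable function $\zeta:\R^3\to[0,1]$, define $\varphi(t,x)=\int|u_1-c|\,\zeta(u)\,g(t,x,u)\,du$. Then, for almost every $x$,
\begin{equation}\label{line}
\left|\int_I\varphi(t,x+ct)\,dt-\kappa\int_I\!\int_X\varphi(t,y)\,dy\,dt\right|\le m+\frac\Sigma2.
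\end{equation}
Moreover,
\begin{equation}\label{glimm}
\int_I\!\int_Xq_1[g]\,dx\,dt\le m^2(1+\kappa|I|)+m\Sigma.
\end{equation}
\end{lemma}

\bepr
On $\R$, let $\psi=\frac12\sgn$. On $\T$, let $\psi(y)=\frac12-y$ for $0<y<1$. In both cases, $|\psi|\le\frac12$ and $\psi'=\delta_0-\kappa$. The function
$$W(t,x)=\iint\psi(y-x)\,\sgn(u_1-c)\,\zeta(u)\,g(t,y,u)\,du\,dy$$
is continuous, because $g\in C(I;L^1)$. It satisfies $|W|\le m/2$. From $(\partial_t+c\partial_y)g=S-(u_1-c)\partial_yg$, we obtain
\begin{equation}\label{W}
(\partial_t+c\partial_x)W=\varphi-\kappa\int_X\varphi\,dy+R,\qquad|R(t,x)|\le\frac12\iint|S(t)|\,du\,dy.
\end{equation}
Integrating along almost every line of slope $c$ gives (\ref{line}).

Now take $\zeta\equiv1$ and $c=v_1$, so that $W$ depends on $(t,x,v)$ and $\varphi=\nu^1_g$. Along almost every characteristic,
$$g\,\nu^1_g=\cT(gW)-SW-gR+\kappa\,g\int_X\nu^1_g\,dy.$$
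The integrals over $I\times X\times\R^3$ of the four terms on the right are at most $m^2$, $m\Sigma/2$, $m\Sigma/2$ and $\kappa m^2|I|$, respectively.
\enpr

\subsection{The large part of the solution}

From now on, $f$ satisfies (\ref{H}). For $L\ge L_0$ and $I\subset[0,T)$ compact, we put
$$g=(f-Lw)_+,\qquad S={\bf1}_{\{f>Lw\}}Q(f),\qquad r(t,x)=\int_{\{f>Lw\}}\jv f\,dv,$$
$$m_L=\sup_{t<T}\int_Xr\,dx,\qquad D_I=\int_I\!\int_X\sigma[f]\,dx\,dt.$$
Then $\cT g=S$, and $m_L,D_I\le H$. Distinguishing between $\jv>R$ and $\jv\le R$, we have
$$m_L\le\frac HR+\frac{RH}{\log(LR^{-k})}\qquad\hbox{whenever }L>R^k.$$
Hence $m_L\to0$ as $L\to\infty$, at a rate that depends only on $k$ and $H$. The constants $C_L$ below depend only on $k,H,L$.

\begin{lemma}\label{l:source}
We have
\begin{gather}
N_I:=\int_I\!\iint_{\{f>Lw\}}f\nu_f\le C_L(1+|I|),\label{N}\\
\Sigma_I:=\int_I\!\iint|S|\le C_L\sqrt{D_I(1+|I|)}.\label{Sig}
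\end{gather}
\end{lemma}

\bepr
Since $f$ is a bounded solution, $\nu_f/\jv$ is bounded over $I$. Thus $N_I$ is finite. By (\ref{net}),
\begin{equation}\label{SN}
\Sigma_I\le D_I+2\sqrt{N_ID_I}.
\end{equation}
We claim that, at almost every $(t,x)$,
\begin{equation}\label{claim}
\int_{\{f>Lw\}}f\nu_f\,dv\le4\,q_1[g]+16\,\sigma[f]+C_L\,r.
\end{equation}
Notice that $\int\jv f\,dv\le r+CL$. If $r\le1$, the left-hand side is at most $r(r+CL)\le C_Lr$. If $r>1$, it is at most $q[f]$. We then apply (\ref{iso}), and we use $0\le f-g\le Lw$ to get
$$q_1[f]\le q_1[g]+CL(r+CL)\le q_1[g]+C_Lr.$$
This proves the claim.

Integrating (\ref{claim}), and using (\ref{glimm}) and then (\ref{SN}), we obtain
$$N_I\le C_L(1+|I|)+4H\Sigma_I\le C_L(1+|I|)+8H\sqrt{HN_I}.$$
This implies (\ref{N}). Then (\ref{SN}) gives (\ref{Sig}).
\enpr

Let $\phi(t,x,v)$ be defined by (\ref{phi}). We apply (\ref{line}) with $c=v_1$ and $\zeta={\bf1}_{\ju>\delta|v|}$. By (\ref{fast}), $\int_X\phi\,dy\le2m_L/\delta$. Therefore, if $|I|\le1$, then for almost every $(x,v)$,
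\begin{equation}\label{small}
\int_I\phi(t,x+tv_1,v)\,dt\le\left(1+\frac2\delta\right)m_L+C_L\sqrt{D_I}.
\end{equation}
The right-hand side involves neither $v$ nor the sup-norm of $f$.

\subsection{Damping in the periodic case}

On the circle, (\ref{line}) is also a lower bound.

\begin{lemma}\label{l:damp}
Let $X=\T$ and $L_0=0$, and let the mass be at least $\mu>0$. There are constants $c_1,C_1>0$, depending only on $k,H,\mu$, such that for almost every $(x,v)$,
\begin{equation}\label{damp}
\int_s^t\nu_f(\tau,x+\tau v_1,v)\,d\tau\ge c_1(t-s)-C_1,\qquad0\le s\le t<T.
\end{equation}
\end{lemma}

\bepr
For $c\in\R$ and $R,A>1$, the mass carried by the velocities with $|u_1-c|<\epsilon$ is at most
$$\frac H{R^2}+\frac H{\log A}+2\pi\epsilon R^2A.$$
The three terms correspond to $|u|>R$, to $f>A$, and to the remainder. We choose $R,A$ and then $\epsilon$ so that the sum is at most $\mu/2$. Then $\iint|u_1-c|f\,du\,dy\ge c_0:=\epsilon\mu/2$, for all $c$ and $t$.

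We apply (\ref{line}) and (\ref{Sig}) with $L=0$, that is $g=f$, and with $\zeta\equiv1$. Since $\nu_f\ge\nu^1_f$, the integral in (\ref{damp}) is at least $c_0(t-s)-C\sqrt{1+t-s}$. This holds almost everywhere for rational $s,t$, hence for all $s,t$ by continuity. We take $c_1=c_0/2$.
\enpr

\subsection{The maximum principle}\label{ss:max}

We fix $\alpha=(1-\theta)/3$ in (\ref{key}). Let $\eta>0$. Consider an interval $I=[s,t]\subset[0,T)$ such that $D_I\le\eta$ and $|I|\le1$. Let $K=\sup_I\|f\|_k$, which is finite. Along almost every characteristic, $h=f/w$ satisfies
$$h'+\nu_fh\le\big((\theta+\alpha)K+C_\alpha L\big)\,\nu_f+C_\alpha K\phi.$$
From (\ref{ode}) and (\ref{small}), we deduce
\begin{equation}\label{boot}
K\le\|f(s)\|_k+(\theta+\alpha)K+C_\alpha L+C_\alpha\beta K,\qquad\beta:=\left(1+\frac2\delta\right)m_L+C_L\sqrt\eta.
\end{equation}
We choose first $L$ large, and then $\eta$ small, so that $C_\alpha\beta\le\alpha$. These choices depend only on $k,L_0,H$. We obtain
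\begin{equation}\label{step}
\sup_I\|f\|_k\le\frac3{1-\theta}\left(\|f(s)\|_k+C_\alpha L\right).
\end{equation}
By (\ref{H}), $[0,T)$ splits into at most $1+T+H/\eta$ consecutive intervals of length at most $1$, on each of which the entropy production is at most $\eta$. Iterating (\ref{step}) proves the first part of the theorem.

When $X=\T$ and $L_0=0$, we can drop the restriction $|I|\le1$. Indeed, cut the integral in (\ref{ode}) into pieces of length at most $1$, starting from the upper end, and apply (\ref{small}) and (\ref{damp}) to each piece. This gives (\ref{boot}) with $\beta$ multiplied by $\sum_{i\ge0}e^{C_1-c_1i}$. That factor does not depend on $L$ or $\eta$. Hence, for a suitable choice of $L$ and $\eta$ depending only on $k,H,\mu$, the estimate (\ref{step}) holds whenever $D_I\le\eta$. Now $1+H/\eta$ intervals suffice, whatever $T$ is.
\enpr

\section{Global existence: proofs}\label{s:exist}

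\subsection{Proof of Theorem \protect\ref{th:per}}

Let $f$ be the maximal solution of Proposition \ref{p:loc}. Its mass and energy are conserved. We integrate (\ref{ent}) and use the elementary inequality
\begin{equation}\label{logm}
f\log^-f\le\omega f+Ce^{-\omega/2},\qquad\forall\,\omega\ge0,
\end{equation}
with $\omega=|v|^2$. This gives (\ref{H}) for every finite $T\le T^*$, with $L_0=0$ and with $H$ depending only on $\iint f_0(\jv^2+\log^+f_0)$. Theorem \ref{th:apriori} yields $T^*=\infty$ and (\ref{unif}). If $f_0$ is smooth and rapidly decaying, this applies to every $k$, and Section \ref{ss:loc} gives the smoothness.
\enpr

\subsection{Proof of Theorem \protect\ref{th:line}}

We need a one-sided form of the weighted $L^1$-estimate that is classical in the spatially homogeneous theory (see for instance \cite{MW}).

\begin{lemma}\label{l:L1}
Let $G,F\ge0$ be functions of $v$, with $\|G\|_k<\infty$ and $\jv^2F\in L^1$. Set $u=(G-F)_+$ and $b=\min(G,F)$. Then
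$${\bf1}_{\{G>F\}}\big(Q(G)-Q(F)\big)\le\Gamma:=Q^+(G,G)-Q^+(b,b)-u\,\nu_G+G\,\nu_{(F-G)_+},$$
and
$$\int\jv^2\,\Gamma\,dv\le\int\jv^3G\,dv\,\int\jv\,|F-G|\,dv.$$
\end{lemma}

\bepr
Where $G\le F$, we have $u=0$ and thus $\Gamma\ge0$. Where $G>F$, we use $Q^+(F,F)\ge Q^+(b,b)$ and $F\nu_F-G\nu_G=-u\nu_G+F\nu_{F-G}$. Next, because $\jv^2$ is a collision invariant,
$$\int\jv^2\big(Q^+(G,G)-Q^+(b,b)\big)=\int\jv^2(G\nu_G-b\nu_b)=\int\jv^2(u\nu_G+b\nu_u).$$
Therefore $\int\jv^2\Gamma\le\int\jv^2G\,\nu_{|F-G|}$.
\enpr

Suppose that $T^*<\infty$. By Theorem \ref{th:apriori} and Proposition \ref{p:loc}, it is enough to establish (\ref{H}) on $[0,T^*)$ in order to reach a contradiction.

Let $G(x,v)$ be a convex combination of $M_-$ and $M_+$, smooth in $x$, which equals $M_\pm$ for $\pm x\ge1$. The residual $R=\cT G-Q(G)$ vanishes for $|x|\ge1$ and decays rapidly in $v$. Let $z=f-G$. Since $|z|=2(G-f)_++z$, Lemma \ref{l:L1} and the conservation laws give
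\begin{equation}\label{zloc}
\partial_t\int\jv^2|z|\,dv+\partial_x\int v_1\jv^2|z|\,dv\le C\int\jv^2|z|\,dv+3\int\jv^2|R|\,dv,
\end{equation}
where $C$ depends only on $M_\pm$.

We test (\ref{zloc}) against $\xi(x/\ell)$, where $\xi$ is a standard cut-off function, equal to $1$ near the origin. On a compact subinterval of $[0,T^*)$, the flux term is bounded uniformly in $\ell$. Hence $Y(t)=\iint\jv^2|z|$ is locally bounded, by Gronwall's Lemma. It follows that $z(t,\ell x,v)\to0$ in $L^1$ as $\ell\to\infty$. Since $z=O(w)$, the flux term actually tends to zero. We infer $Y(t)\le Y(0)+C\int_0^t(1+Y)$, with $C$ depending only on $G$. Thus $Y$ is bounded on $[0,T^*)$.

Suppose first that $M_\pm$ are Maxwellians. We write
$$f\log f-G\log G=\mathcal H+(1+\log G)\,z,\qquad\mathcal H:=f\log\frac fG-f+G\ge0.$$
We have $|1+\log G|\le C\jv^2$. At time zero, $\mathcal H\le|z|\,(1+\log^+(f_0/G))\le C\jv^2|z|$ is integrable. We test (\ref{ent}) against $\xi(x/\ell)$ and let $\ell\to\infty$. By dominated convergence, the flux term tends to $t\int v_1(M_-\log M_--M_+\log M_+)\,dv$. Hence
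$$\iint\mathcal H(t)+\int_0^t\!\!\int\sigma[f]\le C\,(t+Y(0)+Y(t)).$$
Choose $L_0$ so that $L_0w\ge2G$. On the set $\{f>L_0w\}$, we have $f\le2|z|$ and $f\log^+f\le\mathcal H+Cf$. This proves (\ref{H}).

If $M_\pm=0$, then $G=0$. The bound of $Y$ and the conservation of mass give $\iint|x|f\le C(1+t)$. The entropy flux vanishes at infinity in the same way. Then (\ref{ent}) and (\ref{logm}), with $\omega=|x|+|v|^2$, give (\ref{H}) with $L_0=0$.

Smoothness follows as in the periodic case.
\enpr

\subsection{Proof of Theorem \protect\ref{th:wall}}

We adapt the three ingredients: the inequality (\ref{ode}), the physical estimates, and the count of crossings.

\paragraph{The linear estimate.}
Let $j\in\{k-1,k\}$ and $I=[s,t]$. Let $z$, of arbitrary sign and with $\|z\|_j$ bounded on $I$, satisfy (\ref{wall}). Suppose that $h=\jv^j|z|$ obeys
$$\cT h+\nu h\le(A+\theta\chi K)\,\nu+\varphi,$$
where $\nu,\varphi\ge0$, and where the integral of $\varphi$ along almost every characteristic segment is at most $B$. Let $J$ be the essential supremum over $I$ of the absolute values of the two wall fluxes of $z$. A characteristic starts either at time $s$ or at a wall. Thus (\ref{ode}) gives
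$$h\le\|z(s)\|_j+A+B+\theta\chi K+CJ,$$
the last term being present only in the second case. A particle that travels from one wall to the other during $I$ has $|v_1|\ge1/|I|$. Integrating against $|v_1|\jv^{-j}$ at a wall, we therefore obtain
$$J\le C\big(\|z(s)\|_j+A+B+\delta K+|I|\,J\big),$$
where $C$ does not depend on $\delta$. We decrease $\delta$ if necessary, which is allowed by Lemma \ref{l:slow}. There are then constants $\tau_0\in(0,1]$, $C_w$ and $\theta'<1$, depending only on $k,M_0,M_1$, such that
\begin{equation}\label{odew}
\sup_I\|z\|_j\le C_w\big(\|z(s)\|_j+A+B\big)+\theta'K\qquad\hbox{if }|I|\le\tau_0.
\end{equation}

The linear problem that defines $\Phi$ in Proposition \ref{p:loc}, supplemented with (\ref{wall}), is a fixed point equation for $(j_0,j_1)\in L^\infty(I)^2$. The corresponding map is affine and order-preserving. By the calculation above it is contracting if $|I|\le\tau_0$. The proof of Proposition \ref{p:loc} now applies, with (\ref{odew}) in place of (\ref{ode}). Let $f$ be the maximal solution, and suppose that $T^*<\infty$.

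\paragraph{The physical estimates.}
These are classical (see \cite{CI}), and we recall the argument. The mass is conserved. Let $e(t)=\iint|v|^2f$ and $\mathcal J(t)=\int_0^t(j_0+j_1)$. Let $\mathcal O(t)$ be the amount of $|v|^2$ carried to the walls up to time $t$. The energy balance gives
$$e(t)+\mathcal O(t)\le e(0)+C\mathcal J(t).$$
We multiply (\ref{B}) by $(2x-1)v_1$ and integrate. Since $\int v_1^2f(t,i,v)\,dv\ge c\,j_i(t)$ for $i=0,1$, with $c>0$, we get
$$\mathcal J(t)\le C\left(1+\sqrt{e(t)}+\int_0^te\right).$$
By Gronwall's Lemma, $e$, $\mathcal J$ and $\mathcal O$ are bounded on $[0,T^*)$.

At the wall $i$, the emitted flux of $f\log f$ is at most $j_i\log j_i+Cj_i$. By Jensen's inequality for the probability measure $|v_1|M_i\,dv$ on a half-space, the flux that reaches the wall is at least $j_i\log j_i-C\int|v_1|\jv^2f\,dv$, the integral being taken over the incident velocities. The total contribution of the walls to the entropy balance is thus at most $C(\mathcal J+\mathcal O)$. With (\ref{ent}) and (\ref{logm}), this proves (\ref{H}) on $[0,T^*)$ with $L_0=0$.

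\paragraph{The crossings.}
Let $|I|\le\tau_0$, and keep the notations of Lemma \ref{l:source}. We multiply $\cT g=S$ by $(1-x){\bf1}_{v_1<0}$ and integrate. This shows that the flux of $g$ reaching $x=0$ during $I$ is at most $2m_L+\Sigma_I$. The same holds at $x=1$. Since $f\le g+Lw$,
$$\int_Ij_i\,dt\le2m_L+\Sigma_I+CL|I|,\qquad i=0,1.$$
We extend $g$ by zero to $x\in\R$. Then $\cT g$ is the sum of $S$ and of a measure carried by the walls. Its total mass is at most
$$\Sigma_I+2\int_I(j_0+j_1)\,dt\le\Sigma'_I:=5\Sigma_I+8m_L+CL|I|.$$
The conclusions of Lemma \ref{l:cross} hold with $\kappa=0$ and $\Sigma=\Sigma'_I$, as one sees by mollifying $g$ in $x$ and passing to the limit. In the proof of Lemma \ref{l:source}, the term $4H\Sigma_I$ is merely replaced by $20H\Sigma_I+C_L$. Hence (\ref{Sig}) is still valid, and (\ref{small}) becomes
$$\int_I\phi(t,x+tv_1,v)\,dt\le\beta:=5m_L+C_L\big(|I|+\sqrt{D_I}\big).$$

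\paragraph{Conclusion.}
With $K=\sup_I\|f\|_k$, the estimates (\ref{key}) and (\ref{odew}) give
$$K\le C_w\big(\|f(s)\|_k+\alpha K+C_\alpha L+C_\alpha\beta K\big)+\theta'K.$$
We take $\alpha=(1-\theta')/(3C_w)$. We then choose $L$ large and $\eta\le\tau_0$ small, so that $C_\alpha\beta\le\alpha$ whenever $|I|\le\eta$ and $D_I\le\eta$. Finitely many such intervals cover $[0,T^*)$. As in Section \ref{ss:max}, $\|f(t)\|_k$ is bounded on $[0,T^*)$, which is a contradiction.
\enpr

\section{Applications: proofs}\label{s:appl}

\subsection{Proof of Corollaries \protect\ref{c:ws} and \protect\ref{c:weak}}

Let $F$ be a DiPerna--Lions solution. By Lemma \ref{l:L1} with $G=f$, we have $\cT(f-F)_+\le\Gamma$ along almost every characteristic. Each term of $\jv^2\Gamma$ is integrable in $(t,x,v)$ over bounded time intervals. With $Y(t)=\iint\jv^2|F-f|$, we obtain from (\ref{unif})
$$\iint\jv^2(f-F)_+(t)\le\iint\jv^2(f-F)_+(0)+C\int_0^tY.$$
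On the other hand, $\iint\jv^2(F-f)(t)\le\iint\jv^2(F-f)(0)$. Since $|F-f|=2(f-F)_++(F-f)$, we get $Y(t)\le Y(0)+2C\int_0^tY$. This proves Corollary \ref{c:ws}. The same argument applies to any bounded solution $f$ on $\T^3$, on compact subintervals of its interval of existence.

For Corollary \ref{c:weak}, we may assume that $f_0\not\equiv0$. Let $f^n$ be the bounded solution with datum $\min(f_0,n){\bf1}_{|v|\le n}$. These solutions satisfy (\ref{H}) with $L_0=0$, and with $H$ independent of $n$ and $T$. By (\ref{N}) with $L=0$,
$$\int_0^T\!\!\iint f^n\nu_{f^n}\le C(1+T).$$
We use the stability theorem of \cite{DPL}. For a sequence of solutions with bounded mass, energy, entropy and entropy production, it provides a subsequence that converges weakly in $L^1$, locally in time, to a renormalized solution $f$ with the limit datum. Moreover, the velocity averages against bounded, compactly supported functions converge strongly.

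Let $\nu^R_F$ be the minimum of $R$ and of $\int_{|u|\le R}|u-v|F\,du$. Then $\nu^R_{f^n}\to\nu^R_f$ boundedly and locally in measure. We may therefore pass to the limit in the integral of $f^n\nu^R_{f^n}$. Letting $R\to\infty$ gives the announced bound for $f\nu_f$. The gain term has the same integral. Since $f$ solves the equation along almost every characteristic, with an integrable right-hand side, it is a distributional solution.
\enpr

\subsection{Proof of Theorem \protect\ref{th:eq}}

We use two published results about hard spheres on $\T^3$.
\begin{description}
\item[(a)] (Lions \cite{Lio}, Part I.) Let $F$ be a DiPerna--Lions solution that satisfies the entropy inequality. Every sequence $t_n\to\infty$ has a subsequence along which $F(t_n+\cdot)$ converges in $L^1((0,1)\times\T^3\times\R^3)$ to a Maxwellian that does not depend on $(t,x)$.
\item[(b)] (Gualdani, Mischler and Mouhot \cite{GMM}, Theorems 1.1 and 5.3.) Let $[\![z]\!]=\int\jv^3\|z(\cdot,v)\|_{L^\infty_x}dv$, and let $M$ be a Maxwellian. There is $\epsilon_M>0$ with the following property. If $F_0\ge0$ has the same mass, momentum and energy as $M$, and if $[\![F_0-M]\!]\le\epsilon_M$, then $F_0$ generates a global, non-negative, conservative solution, and $[\![F(t)-M]\!]$ decays exponentially.
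\end{description}
The solution in (b) has the properties used in the proof of Corollary \ref{c:ws}. It therefore coincides with any bounded solution having the same datum.

Let $z=f-M$ and $\rho(t,x)=\int|z|\,dv$. By (\ref{unif}), no energy is lost in the limits of (a), and so all these limits equal $M$. Since $\cT z=Q(f)$ is bounded in $L^1$, the function $t\mapsto\|z(t)\|_{L^1}$ is Lipschitz. Hence $\|\rho(t)\|_{L^1(\T)}\to0$.

Let us upgrade this to uniform convergence. We have
$$(\cT+\nu_f)z=Q^+(f+M,z)-M\nu_z.$$
The integrals of $w$ over planes are uniformly bounded. By (\ref{Carl}), (\ref{unif}) and the Cauchy--Schwarz inequality, the right-hand side is therefore bounded by
$$C\int|z(u)|\left(\frac1{|u-v|}+\ju\right)du\le C\sqrt\rho.$$
With (\ref{damp}), Duhamel's formula gives
\begin{equation}\label{duh}
|z(t,x,v)|\le Ce^{-c_1t}+C\int_0^te^{-c_1\tau}\sqrt{\rho(t-\tau,x-\tau v_1)}\,d\tau.
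\end{equation}
Because $\rho$ is bounded and periodic,
$$\int_{-R}^R\sqrt{\rho(t-\tau,x-\tau v_1)}\,dv_1\le\min\left\{CR,\ \Big(2R+\frac1\tau\Big)\|\rho(t-\tau)\|_{L^1}^{1/2}\right\}.$$
We integrate (\ref{duh}) over $|v|\le R$, and we use $|z|\le Cw$ for $|v|>R$. By dominated convergence,
$$\limsup_{t\to\infty}\|\rho(t)\|_{L^\infty}\le CR^{3-k},\qquad\forall\,R\ge1.$$
Thus $\|\rho(t)\|_{L^\infty}\to0$, and then $\|z(t)\|_{L^\infty}\to0$ by (\ref{duh}). Since $|z|\le Cw$, we infer $[\![z(t)]\!]\to0$.

Statement (b), applied from a large time on, shows that $\|\rho(t)\|_{L^\infty}$ decays exponentially. By (\ref{duh}), so does $\|z(t)\|_{L^\infty}$. We conclude by interpolation with (\ref{unif}).
\enpr

\subsection{Proof of Corollary \protect\ref{c:3d}}

Choose $T$ so that $[\![f(T)-M]\!]\le\epsilon_M/2$. Let $F$ be the maximal bounded solution with datum $F_0$. By (\ref{A}) and (\ref{ode}), applied on successive short intervals, $\|F(t)\|_k$ cannot blow up as long as $\sup_x\int\jv F\,dv$ stays bounded.

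The difference $z=F-f$ solves
$$(\cT+\nu_F)z=Q^+(F,F)-Q^+(f,f)-f\nu_z.$$
As long as $\|z\|_{k-1}\le1$, the estimates (\ref{diff}), (\ref{ode}) and (\ref{unif}) give $\|z(t)\|_{k-1}\le Ce^{Ct}\epsilon$, where $C$ depends only on $f_0$. If $\epsilon$ is small, $F$ thus exists up to time $T$. Moreover $[\![F(T)-M]\!]\le\epsilon_M$, because $k-1>6$. From time $T$ on, $F$ coincides with the solution given by (b), for which $\sup_x\int\jv F\,dv$ is bounded. Hence $F$ is global.
\enpr

\end{document}
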